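\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newenvironment{rmk}{\medskip\noindent{\bf Remark.}}{\hfill $\Box$\medskip}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\s}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\SW}{\mathcal{SW}}

\begin{document}

\title[Exotic diffeomorphisms of odd prime order]{Exotic diffeomorphisms of odd prime order on some 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If a diffeomorphism of odd prime order $p$ of a 4-manifold is smoothly isotopic to the identity, then under suitable hypotheses the $G$-monopole invariants of a covering space satisfy a congruence modulo $p^2$.

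We construct manifolds on which this congruence fails. For every odd prime $p$ we obtain a closed 4-manifold with fundamental group $\Z_p$ and a diffeomorphism of order $p$ which is isotopic to the identity topologically but not smoothly.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a closed oriented smooth 4-manifold. The kernel of
$$\pi_0\mathrm{Diff}(X)\longrightarrow\pi_0\mathrm{Homeo}(X)$$
measures the difference between smooth and topological isotopy.

\begin{defn}
A diffeomorphism of $X$ is \emph{exotic} if it is isotopic to the identity through homeomorphisms, but not through diffeomorphisms.
\end{defn}

Ruberman \cite{rub1,rub2} found the first exotic diffeomorphisms, and his examples have infinite order in $\pi_0\mathrm{Diff}(X)$. Kronheimer and Mrowka \cite{KM} found an exotic class of order 2, the Dehn twist on the neck of $K3\#K3$. Examples are now known on irreducible and on aspherical manifolds \cite{BK2,KLMM}. Recently Kang, Park and Taniguchi \cite{KPT} showed that a certain smooth involution of $S^4$ is exotic, so an exotic diffeomorphism can even be periodic.

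This leaves the question of odd orders. Can an exotic diffeomorphism have odd order, either as a map or as a mapping class? As far as we know, no exotic class of odd order has been found on any closed 4-manifold. The usual invariants are poorly suited to the question. Integer invariants such as Ruberman's vanish on torsion, and the torsion detected by the one-parameter Bauer-Furuta invariants in \cite{KM,bar2,KPT} is 2-primary. We show that every odd prime occurs.

\begin{thm}\label{main}
For every odd prime $p$ there is a closed oriented smooth 4-manifold $X$, with $\pi_1(X)=\Z_p$ and $b_2(X)=22$, which has an exotic diffeomorphism $g$ satisfying $g^p=\mathrm{Id}$. In particular the kernel of $\pi_0\mathrm{Diff}(X)\to\pi_0\mathrm{Homeo}(X)$ contains an element of order $p$. There are infinitely many such $X$, pairwise homeomorphic and pairwise non-diffeomorphic.
\end{thm}

The method comes from Sung's work \cite{sung} on $G$-monopole invariants. These invariants, introduced by Ruan \cite{ruan}, count the solutions of the Seiberg-Witten equations which are invariant under a finite group. Sung glued $|G|$ copies of a manifold along a free orbit, and showed that the invariant solutions see only one of the copies. We arrange $p$ copies of a knot surgery in the universal cover of $X$, on which $\Z_p\times\Z_p$ acts. One subgroup of order $p$ preserves each copy, so its invariant solutions see all $p$ of them. The other subgroups permute the copies freely and see only one. The two counts differ by a multiple of $p$ which is not a multiple of $p^2$, and we prove that this is impossible when $g$ is smoothly isotopic to the identity.

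The construction starts from any simply connected manifold of the following kind.

\begin{thm}\label{general}
Let $p$ be an odd prime, and let $G=\langle g\rangle\cong\Z_p$ act smoothly and effectively on a closed simply connected symplectic 4-manifold $S$ with $b_2^+(S)>1$. The action need not be symplectic. Suppose that
\begin{enumerate}
\item $G$ acts trivially on $H^2(S;\Z)$, and the complement of the fixed set $\Fix$ is simply connected;
\item $S-\Fix$ contains a torus $F$ with $[F]\neq0$ in $H_2(S;\Q)$, which has an invariant tubular neighborhood $\nu F=S^1\times S^1\times D^2$ on which $g$ rotates the first circle by $2\pi/p$;
\item the curve $v=\{1\}\times S^1\times\{1\}$ is null-homotopic in $S-\mathrm{int}\,\nu F-\Fix$.
\end{enumerate}
Then there are infinitely many pairwise non-diffeomorphic closed oriented smooth $G$-manifolds $X$, all equivariantly homeomorphic, such that $\pi_1(X)=\Z_p$, $b_2(X)=b_2(S)$, and $g$ is an exotic diffeomorphism of $X$.
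\end{thm}

The closest earlier result is that of \cite{KPT}, where an involution is shown to be exotic by a congruence modulo 8 for a count of real monopoles. Our obstruction, like Baraglia's invariant in \cite{bar2}, is available when the ordinary invariant vanishes. It uses the deck group of a covering in an essential way, and we do not know whether a closed \emph{simply connected} 4-manifold can have an exotic diffeomorphism of odd order.

The congruence is proved in Section 2 and Theorem \ref{general} in Section 3. The last section gives a pair $(S,F)$ with $b_2(S)=22$ for each $p$, which proves Theorem \ref{main}.

\section{$G$-monopole invariants and isotopy}

From now on $p$ is an odd prime, $\zeta=e^{2\pi i/p}$, and $G=\langle g\rangle$ and $\Gamma=\langle\gamma\rangle$ are groups of order $p$. In this section $G\times\Gamma$ acts smoothly on a closed oriented simply connected 4-manifold $Y$, and we assume the following.
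\begin{enumerate}
\item[(a)] No element outside $G$ has a fixed point.
\item[(b)] The quotient $X=Y/\Gamma$ has $b_2^+(X)>1$.
\item[(c)] $G$ acts trivially on $H^2(Y;\Z)$ and on $H^2(X;\Z)$.
\end{enumerate}
For $k\in\Z_p$ put $H_k=\langle g^k\gamma\rangle$, so that $H_0=\Gamma$. Each $H_k$ acts freely. By (c), $H^2(Y/H_k;\R)=H^2(Y;\R)^\Gamma$ for every $k$, so we can use one homology orientation for all the manifolds $Y/H_k$.

Let $\s$ be a $\Gamma$-invariant Spin$^c$ structure on $Y$ with
\begin{equation}\label{dimzero}
c_1^2(\s)=2\chi(Y)+3\sigma(Y).
\end{equation}
Since $H^3(H_k;\Z)=0$ and $H^2(H_k;\Z)=\Z_p$, there are exactly $p$ Spin$^c$ structures $\ft$ on $Y/H_k$ which pull back to $\s$. They correspond to the $p$ lifts of the $H_k$-action to $\s$. For a free action, the $H_k$-monopole invariant of a lift is the Seiberg-Witten invariant of the corresponding $\ft$; see \cite{RW,naka} and \cite[Section 2]{sung}. We add these invariants and put
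$$n_k(\s)=\sum_{\ft}SW(Y/H_k,\ft)\in\Z .$$
By (\ref{dimzero}) all the moduli spaces here have expected dimension 0. So the Dirac operator of every such $\ft$ has complex index
$$d=\tfrac12\,(b_2^+(X)+1).$$

\begin{thm}\label{cong}
\begin{enumerate}
\item $n_k(\s)\equiv n_0(\s)$ mod $p$ for all $k$.
\item Suppose that $SW(X,\ft)=0$ for each of the $p$ structures $\ft$ on $X$ which pull back to $\s$. If $g:X\to X$ is smoothly isotopic to the identity, then
$$\sum_{k=1}^{p-1}k^{-1}\,\frac{n_k(\s)}{p}=0\quad\text{in }\Z_p .$$
\end{enumerate}
\end{thm}

Congruences like (1) go back to \cite{fang,RW,naka}. The proof of both parts uses a $K$-theoretic invariant and its localization, in the manner of Baraglia \cite{bar1}. We need it for families as well, so we give the construction.

First we lift the whole group to $\s$. Choose $\ft$ on $X$ pulling back to $\s$. By (c), $g$ lifts to an automorphism of $\ft$. Its $p$-th power is a $G$-invariant gauge transformation. As $H^1(X;\Z)=0$, this is $e^{i\phi}$ for a $G$-invariant real function $\phi$, and multiplying the lift by $e^{-i\phi/p}$ gives a lift of order $p$. Pulling back, we get an action of $G\times\Gamma$ on $\s$.

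We consider a finite group $K$ acting fiberwise on a bundle with fiber $Y$ over a connected finite complex $B$, in one of two situations.
\begin{enumerate}
\item[(I)] $B$ is a point and $K=G\times\Gamma$.
\item[(II)] $K=\Gamma$, and the bundle is a $\Gamma$-cover of a smooth $X$-bundle which has a fiberwise Spin$^c$ structure extending $\ft$. The monodromy acts trivially on $H^2(Y;\Z)$.
\end{enumerate}
Choose invariant metrics and reference connections on the fibers. Finite-dimensional approximation of the Seiberg-Witten equations \cite{BF,sz1,sz2,BK1} gives a fiberwise based $K\times S^1$-map
$$f:(V\oplus U)^+\longrightarrow(V'\oplus U\oplus H^+)^+ ,$$
well defined up to suspension and homotopy. Here $V$ and $V'$ are complex $K$-bundles on which $S^1$ acts by scalars, and $D=V-V'$ is the index bundle of the Dirac operator. The bundles $U$ and $H^+$ are real with trivial $S^1$-action, and $f$ is the inclusion on $U$. Suspending by a second copy of $U$, we may assume that $U$ is complex.

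The fiber of $H^+$ is the space of self-dual harmonic forms on $Y$. Since the monodromy is trivial, projection to a fixed $\Gamma$-invariant maximal positive subspace of $H^2(Y;\R)$ makes $H^+$ a product bundle. Put $J=H^+\oplus\R$. An element without fixed points has Lefschetz number and equivariant signature zero, so $\gamma$ has trace 0 on $J$. Hence $J\cong\R[\Gamma]^{2d}$. Give $J$ a constant complex structure which is compatible with the homology orientation on $J^\Gamma$, and in which $\gamma$ has each of the eigenvalues $\zeta,\dots,\zeta^{(p-1)/2}$ with multiplicity $2d$. In situation (I), $G$ acts trivially on $J$.

Fix a nonzero vector $\omega\in(H^+)^\Gamma$. Then $f^{-1}(\omega)$ is compact and disjoint from $U$. Put
$$P=\big((V-0)/S^1\big)\times_B(\R\oplus U)\cong\PP(V)\times_B(\C\oplus U),$$
$$E=\big(V'\otimes\mathcal O(1)\big)\oplus U\oplus J ,$$
and let $\pi:P\to B$ be the projection. The map $f-\omega$, together with the identity of the factor $\R$, defines a section $\psi$ of $E$ on the open subset of $P$ where $f$ is finite. Its zero set is compact. So the Koszul complex of $\psi$ is a class in the compactly supported $K$-equivariant $K$-theory of $P$. The fibers of $\pi$ are complex manifolds, and we define
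$$\Theta\in K_K(B)=R(K)\otimes K(B)$$
to be the push-forward of this class.

Homotopies of $f$ do not change $\Theta$. Neither do suspensions, by the Thom isomorphism and the functoriality of the push-forward. The class $\Theta$ is natural under pull-back and under the Borel construction. For $h\in K$ we write $\Theta(h)\in\Z[\zeta]\otimes K(B)$ for the result of evaluating characters at $h$.

\begin{lem}\label{local}
There is a root of unity $c\in\Z[\zeta]$ with the following properties.
\begin{enumerate}
\item In situation {\rm (I)}, $\Theta(g^k\gamma)=c\,n_k(\s)$ for every $k$.
\item In situation {\rm (II)}, suppose that $SW(X,\ft')=0$ for all $\ft'$ pulling back to $\s$. Then the degree 2 part of $\mathrm{ch}\,\Theta(\gamma)$ is $\frac12cpd$ times an integral class.
\end{enumerate}
\end{lem}

\begin{proof}
Let $h=g^k\gamma$, with $k=0$ in situation (II). The fixed set of $h$ in $P$ is the disjoint union of the spaces
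$$P_\lambda=\PP(V_\lambda)\times_B(\C\oplus U^h),\qquad\lambda^p=1,$$
where $V_\lambda$ is the $\lambda$-eigenbundle of $h$. On $P_\lambda$ the section $\psi$ takes values in $E^h$. There it comes from the part of $f$ fixed by $(h,\lambda^{-1})$, which is the monopole map of $Y/H_k$ for a Spin$^c$ structure $\ft_\lambda$. The $\ft_\lambda$ are the $p$ structures which pull back to $\s$.

Let $e_\lambda\in H_c^*(P_\lambda;\Z)$ be the Euler class of this section. Its degree is the fiber dimension of $P_\lambda$. By \cite[Proposition 3.3]{BF},
$$\pi_*e_\lambda=\epsilon\, SW(Y/H_k,\ft_\lambda),$$
where the sign $\epsilon$ depends only on orientation conventions, and not on $k$ or $\lambda$.

The vertical tangent bundle of $P$, minus $E$, equals $D\otimes\mathcal O(1)-J$. The localization theorem \cite{AS} and the Riemann-Roch theorem give
$$\mathrm{ch}\,\Theta(h)=\sum_\lambda\pi_*(e_\lambda\Phi_\lambda).$$
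Here $\Phi_\lambda$ is a multiplicative characteristic class of $D\otimes\mathcal O(1)-J$ on $P_\lambda$. To a line bundle with first Chern class $y$ and $h$-eigenvalue $\xi$ it assigns $y/(1-e^{-y})$ if $\xi=1$, and $(1-\xi^{-1}e^{-y})^{-1}$ otherwise.

Every eigenbundle of $h$ in $D$ has rank $d$, since it is the index bundle for one of the $\ft_\lambda$. The same is therefore true of $D\otimes\mathcal O(1)$ on $P_\lambda$. Also $h$ acts on $J$ as $\gamma$ does. So the constant term of $\Phi_\lambda$ is
$$c'=\prod_{j=1}^{(p-1)/2}(1-\zeta^{-j})^{2d}\prod_{j=1}^{p-1}(1-\zeta^{-j})^{-d}=\prod_{j=1}^{(p-1)/2}(-\zeta^{-j})^d ,$$
which is independent of $k$ and $\lambda$. This proves (1) with $c=\epsilon c'$.

Let $x=c_1(\mathcal O(1))$. The degree 2 part of $\Phi_\lambda/c'$ is the sum of a class pulled back from $B$ and of
$$d\Big(\frac12+\sum_{j=1}^{p-1}\frac1{1-\zeta^j}\Big)x=\frac{pd}{2}\,x .$$
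Under the hypothesis of (2) we have $\pi_*e_\lambda=0$, so the class from $B$ contributes nothing. The class $\pi_*(e_\lambda x)$ is integral, and (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cong}]
Write $n_k=n_k(\s)$, and let $\rho$ be the character of $G$ with $\rho(g)=\zeta$. Take $\Theta\in R(G)\otimes R(\Gamma)$ from situation (I) and evaluate the second factor at $\gamma$. The result is $\sum_{m=0}^{p-1}a_m\rho^m$ with $a_m\in\Z[\zeta]$, and Lemma \ref{local} gives
\begin{equation}\label{fourier}
\sum_m a_m\zeta^{km}=c\,n_k .
\end{equation}
Modulo $1-\zeta$ the left side does not depend on $k$. This proves (1).

For (2), let $B_0=S^1\cup_pD^2$ be the 2-skeleton of $BG$. The Borel construction gives a bundle of type (II) over $B_0$. The group $\tilde K(B_0)\cong\Z_p$ is generated by $\ell=\rho-1$, and $\ell^2=0$. So the reduced part of $\Theta(\gamma)$ for this bundle is
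\begin{equation}\label{reduced}
\Big(\sum_{m=0}^{p-1} m\,a_m\Big)\ell\ \in\ \Z[\zeta]\otimes\tilde K(B_0)=\Z[\zeta]/p .
\end{equation}

Suppose that $g$ is smoothly isotopic to the identity of $X$. Lift the isotopy to $Y$, starting at the identity. It ends at some $g\gamma^j$, which then has Lefschetz number $\chi(Y)>0$. By (a), $j=0$. So the part of our bundle over $S^1\subset B_0$, which is the mapping torus of $g$, is $\Gamma$-equivariantly trivial. Since $H^2(X\times S^1;\Z)=H^2(X;\Z)$, its fiberwise Spin$^c$ structure is isomorphic to the constant one. We can therefore extend the bundle, as a bundle of type (II), over
$$B=B_0\cup_{S^1}D^2\simeq S^2 .$$

Let $\beta\in\Z[\zeta]$ be the coefficient of a generator of $\tilde K(B)\cong\Z$ in $\Theta(\gamma)$. Lemma \ref{local}(2) gives $2\beta\in p\Z[\zeta]$, and hence $\beta\in p\Z[\zeta]$. Restricting to $B_0$, we see that (\ref{reduced}) vanishes.

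Now invert (\ref{fourier}). We have $n_0=0$, and $\sum_{m=0}^{p-1}m\xi^m=p/(\xi-1)$ for every $p$-th root of unity $\xi\ne1$. Hence
$$\sum_m m\,a_m=c\sum_{k=1}^{p-1}\frac{n_k}{\zeta^{-k}-1}\ \in\ p\Z[\zeta].$$
By (1), $p$ divides every $n_k$. Multiplying by $(\zeta^{-1}-1)/(cp)$ gives
$$\sum_{k=1}^{p-1}\frac{n_k}{p}\cdot\frac{\zeta^{-1}-1}{\zeta^{-k}-1}\ \in\ (1-\zeta)\Z[\zeta].$$
The second factor of the $k$-th term is a unit congruent to $k^{-1}$ modulo $1-\zeta$. This proves (2).
\end{proof}

\section{Torus surgeries and $G$-monopole invariants}

Let $(S,F)$ be as in Theorem \ref{general}. We construct three $G$-manifolds $X_0,X_1,X_2$. On $X_0$ it will be easy to see that $g$ is topologically isotopic to the identity. The other two are equivariantly homeomorphic to $X_0$. The passage to $X_1$ makes the numbers $n_k$ nonzero modulo $p$, and the passage to $X_2$ violates Theorem \ref{cong}(2).

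Choose an invariant tubular neighborhood $\nu\Fix$ of the fixed set, disjoint from $\nu F$. Put $\bar S^1=S^1/G$ and
$$A=(S-\mathrm{int}\,\nu F-\mathrm{int}\,\nu\Fix)/G .$$
For a compact oriented 3-manifold $N$ with $\partial N=\partial(S^1\times D^2)$, define
$$X(N)=(S-\mathrm{int}\,\nu F)\cup(S^1\times N),\qquad W(N)=A\cup(\bar S^1\times N).$$
The group $G$ acts on $X(N)$, rotating the circle of $S^1\times N$, and $W(N)$ is the quotient of the exterior of the fixed set. We regard $v$ as a curve on $\partial N$. By hypothesis it is null-homotopic in $A$.

Let $L$ be the lens space $L(p,1)$, and identify $\pi_1(L)$ with $\Gamma$. Put
$$N_0=(S^1\times D^2)\# L,\qquad X_0=X(N_0),\qquad W_0=W(N_0).$$
Thus $\pi_1(N_0)=\langle v\rangle*\Gamma$, and filling $N_0$ along $v$ gives $L$.

\begin{lem}\label{start}
We have $\pi_1(W_0)=G\times\Gamma$, where the circle $\bar S^1$ represents $g$. The diffeomorphism $g$ of $X_0$ is topologically isotopic to the identity.
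\end{lem}

\begin{proof}
Let $L^\circ$ be $L$ with an open ball removed. Then $X_0=S'\cup(S^1\times L^\circ)$, where $S'$ is the exterior in $S$ of an invariant circle in $\nu F$. The quotient $(S-\Fix)/G$ has fundamental group $G$, generated by $\bar S^1$. The first claim follows from van Kampen's theorem.

The manifold $S'$ is simply connected, and its boundary is $S^1\times S^2$. The free abelian group $H_2(S')$ is an extension of $H_2(S)$ by the class of the normal sphere. So $g$ acts on it unipotently, and hence trivially because $g$ has finite order.

Rotate $S^1\times L^\circ$ back by $2\pi/p$, and cut this isotopy off in a collar of $\partial S'$. This shows that $g$ is isotopic to a diffeomorphism which is supported in $S'$ and acts trivially on $H_2(S')$. Now we use a theorem of Orson and Powell \cite{OP}: if a compact simply connected 4-manifold has connected boundary with $b_1\le1$, then a homeomorphism which fixes the boundary and acts trivially on $H_2$ is topologically isotopic to the identity relative to the boundary.
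\end{proof}

We choose two knots in $N_0$. The first, $\delta$, is isotopic in $L$ to the core of a Heegaard solid torus, and is nonzero in $H_1(N_0;\Q)$. Such a knot is obtained by taking the band sum of a core in $L^\circ$ with a parallel copy of $v$. Choose a basis $\mu,\gamma'$ of $H_1(\partial\nu\delta)$ such that $\mu$ bounds a disk in the solid torus $L-\mathrm{int}\,\nu\delta$. Then $\mu$ is homologous in $\nu\delta$ to $\pm p\delta$, and $\gamma'$ represents a generator of $\Gamma$. We take this generator to be $\gamma$.

For the second knot, take a collar of $\partial N_0$ disjoint from $\nu\delta$, and let $x$ be the copy of $v$ on its inner boundary torus. Take an annular neighborhood of $x$ in that torus. Join its two boundary circles by a band outside the collar and $\nu\delta$, so as to get an oriented punctured torus $\Sigma$. We choose the band so that the curve $y$ dual to $x$ on $\Sigma$ represents $\gamma v\gamma^{-1}$. Then the knot $e=\partial\Sigma$ represents the commutator $[v,\gamma v\gamma^{-1}]$, up to conjugacy and orientation.

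Let $\mu_e$ be the meridian of $e$ and $\lambda_e$ the longitude given by $\Sigma$. Let $N_1$ be the result of Dehn surgery on $e$ with slope $\mu_e+\lambda_e$, and put
$$X_1=X(N_1),\qquad W_1=W(N_1).$$
Since $e$ is null-homologous, $H_1(N_1)=H_1(N_0)=\Z v\oplus\Z_p$. In particular $X_1$ has the rational homology of $S$, and $[F]\ne0$ in $H_2(X_1;\Q)$.

In the 3-torus $\bar S^1\times\partial\nu\delta\subset W_1$, let $T$ be a linear torus spanned by the classes
$$s=[\bar S^1]+\gamma'\qquad\text{and}\qquad\mu .$$
We frame $T$ by its translates in a collar of this 3-torus. For $m\ge1$ let $K_m$ be a knot in $S^3$ with Alexander polynomial
$$\Delta_m(t)=t^m-1+t^{-m},$$
which exists by Seifert's realization theorem, and let $E_m$ be its exterior. Let $W_2$ be the result of knot surgery \cite{FS1} on $T$. That is, we replace $\nu T$ by $S^1\times E_m$, gluing the circle factor to $s$, the meridian of $K_m$ to $\mu$, and the longitude of $K_m$ to the meridian of $T$.

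\begin{lem}\label{maps}
There are maps $W_2\to W_1\to W_0$ which are the identity outside the regions of surgery and induce isomorphisms on fundamental groups.
\end{lem}

\begin{proof}
Put
$$W'=A\cup\big(\bar S^1\times(N_0-\mathrm{int}\,\nu e-\mathrm{int}\,\nu\delta)\big).$$
Push $\Sigma$ off itself toward the side on which $x$ moves into the collar. The push-off of $x$ is homotopic to $v$ in the collar, so it is null-homotopic in $W'$. The longitude $\lambda_e$ is conjugate to the commutator of the push-offs of $x$ and $y$. Hence
\begin{equation}\label{lambda}
\lambda_e=1\quad\text{in }\pi_1(W').
\end{equation}
So killing $\mu_e+\lambda_e$ has the same effect on fundamental groups as killing $\mu_e$. Therefore any map $W_1\to W_0$ which is the identity outside $\bar S^1\times\nu e$ is an isomorphism on $\pi_1$.

To construct such a map, let $\Lambda$ be the space of maps $\bar S^1\to W_0$, and let $j:N_0\to\Lambda$ be adjoint to the inclusion of $\bar S^1\times N_0$. The kernel of the evaluation map $\pi_1(\Lambda)\to\pi_1(W_0)$ is a quotient of $\pi_2(W_0)$, so it is abelian. It contains $j_*v$ and $j_*(\gamma v\gamma^{-1})$. Hence $j$ is null-homotopic on $e$, and so on $\lambda_e$.

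It follows that $j|_{\partial\nu e}$ is homotopic to a map which is constant on an annulus around $\lambda_e$. If $\varphi$ is the Dehn twist of $\partial\nu e$ along $\lambda_e$, then $j\circ\varphi\simeq j$ on $\partial\nu e$. Since $j$ extends over $\nu e$, so does $j\circ\varphi$. The new solid torus is glued in by $\varphi^{\pm1}$, so $j|_{\partial\nu e}$ extends over it. The adjoint of this extension gives the map $W_1\to W_0$.

The map $W_2\to W_1$ comes from a map $E_m\to S^1\times D^2$ which is a homeomorphism on the boundary. We claim that the push-off of $\mu$ is null-homotopic in $W_1-\mathrm{int}\,\nu T$. In the fundamental group of $W_1-\bar S^1\times\nu\delta$ the curve $v$ is trivial. So is $\mu_e$, by (\ref{lambda}) and the surgery relation. The homomorphism from $\pi_1(N_0-\nu e-\nu\delta)$ to this group therefore factors through $\pi_1(L-\nu\delta)$, in which $\mu$ is trivial. This proves the claim.

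The meridian of $K_m$ normally generates $\pi_1(E_m)$. By the claim, the whole of $\pi_1(E_m)$ dies in $W_2$, including the longitude, which is the meridian of $T$. Van Kampen's theorem now gives $\pi_1(W_2)\cong\pi_1(W_1)$.
\end{proof}

The first half of this proof is a loop space version of the degree one maps given by surgery on null-homotopic knots \cite{BW}.

We identify each $\pi_1(W_i)$ with $G\times\Gamma$. Let $X_2$ be the $G$-cover of $W_2$ with $\nu\Fix$ glued back in. The fundamental groups of the components of $\partial W_i$ map onto $G$. So the universal cover of $W_i$, together with $p$ copies of $\nu\Fix$, is a closed simply connected manifold $Y_i$. The group $G\times\Gamma$ acts on $Y_i$, every isotropy group is $G$ or trivial, and $Y_i/\Gamma=X_i$.

\begin{thm}\label{homeo}
The $G$-manifolds $X_1$ and $X_2$ are equivariantly homeomorphic to $X_0$. Hence $g$ is topologically isotopic to the identity on each of them.
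\end{thm}

\begin{proof}
We use topological surgery, as Kim and Ruberman \cite{KR} did for knotted surfaces. Let $q:W_i\to W_0$ be the map of Lemma \ref{maps}, and put $\pi=G\times\Gamma$. The map $q$ is the identity on the boundary, so it has degree one. It is an isomorphism on $\pi_1$. By duality, its lift to the universal covers has a homology kernel only in degree 2, and this kernel is free abelian. Torus surgeries preserve the Euler characteristic, so the kernel is zero. Thus $q$ is a homotopy equivalence.

By duality in dimension 4, the Whitehead torsion of $q$ is minus its own conjugate. The group $Wh(\Z_p\times\Z_p)$ is torsion-free and conjugation acts trivially on it \cite{oliver}. So $q$ is simple.

A normal invariant in $[W_0/\partial W_0,G/TOP]$ is determined by a class $\kappa\in H^2(W_0,\partial W_0;\Z_2)$ and by the change of signature, which is zero for a homotopy equivalence. We use two facts, for which see \cite{KT}.
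\begin{enumerate}
\item[(i)] A homotopy equivalence changes the Kirby-Siebenmann invariant by $\kappa^2$.
\item[(ii)] Let $\alpha\in\pi_2(W_0)$. Pinch off a 4-sphere from $W_0$ and map it to $W_0$ by $\alpha\circ\eta^2$. This gives a self-equivalence, fixed on the boundary and trivial on $\pi_1$ and on cohomology, whose class $\kappa$ is dual to $(1+\langle w_2,\alpha\rangle)\alpha$ \cite{CH}.
\end{enumerate}
Both manifolds are smooth, so (i) gives $\kappa^2=0$ for $q$. Since $\pi$ has odd order, every class in $H_2(W_0;\Z_2)$ is spherical. Choose $\alpha$ dual to $\kappa$. Then $\langle w_2,\alpha\rangle=\kappa^2=0$. After composing $q$ with the map in (ii), we may therefore assume that its normal invariant is trivial.

Finally $L_5^s(\Z[\pi])=0$ because $\pi$ has odd order \cite{bak}, and the surgery sequence is exact for finite fundamental groups \cite[Section 11.3]{FQ}. So $q$ is homotopic, relative to the boundary, to a homeomorphism. Its lift to the $G$-covers is equivariant and is the identity on the boundary, so it extends over $\nu\Fix$. The last assertion follows from Lemma \ref{start}.
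\end{proof}

The actions on $Y_1$ and $Y_2$ satisfy the assumptions of Section 2. We have already seen (a), and (b) holds because $b_2^+(X_i)=b_2^+(S)$. By Theorem \ref{homeo}, $g$ acts trivially on $H^2(X_i;\Z)$. The fixed set of $g$ in $Y_i$ has Euler characteristic $p\chi(S)=\chi(Y_i)$, so the Lefschetz formula shows that $g$ acts trivially on $H^2(Y_i;\Z)$. This gives (c).

We turn to the smooth invariants. For a closed 4-manifold $Z$ with $b_2^+>1$, write
$$\SW_Z=\sum_\ft SW(Z,\ft)\,e^{c_1(\ft)}\in\Z[H^2(Z;\Z)].$$
Our manifolds have no 2-torsion in $H^2$, so $c_1(\ft)$ determines $\ft$. We use the following consequence of Taubes' product formula along 3-tori \cite{T3} and the Meng-Taubes theorem \cite{MT}. It extends the knot surgery formula of Fintushel and Stern \cite{FS1}.

Let $C\subset Z$ be a torus of square zero with $[C]\neq0$ in $H_2(Z;\Q)$. Let $N$ be the exterior of a null-homologous knot in a rational homology 3-sphere, and let $\Delta_N$ be the symmetrized order of the first homology of its infinite cyclic cover. Form $Z_N$ by replacing $\nu C$ with $S^1\times N$, gluing the longitude to the meridian of $C$. Then
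\begin{equation}\label{knot}
\SW_{Z_N}=\pm\,\SW_Z\cdot\Delta_N\big(e^{2[C]}\big).
\end{equation}
Here $[C]$ also denotes the dual cohomology class, and cohomology groups are identified by the degree one map $Z_N\to Z$. In general (\ref{knot}) holds in the group ring of $H^2$ modulo torsion. For a knot in $S^3$ it holds in the group ring of $H^2$ itself.

\begin{lem}\label{nonzero}
There is a $\Gamma$-invariant Spin$^c$ structure $\s_0$ on $Y_1$, satisfying (\ref{dimzero}), such that $p$ does not divide $n_1(\s_0)$. It is the pull-back of a structure on $X_1$ whose first Chern class vanishes on $F$.
\end{lem}

\begin{proof}
We first show that $\Delta_{N_1}\not\equiv0$ mod $p$. Use homology with coefficients in the field $\mathbb K=\mathbb F_p(t)$, twisted by $v\mapsto t$ and $\gamma\mapsto1$. We must show that $H_1(N_1;\mathbb K)=0$.

Since $N_0\simeq S^1\vee(S^1\cup_pD^2)$, the space $H_1(N_0;\mathbb K)$ is one-dimensional, spanned by $\gamma$. The Fox derivative of $[v,\gamma v\gamma^{-1}]$ with respect to $\gamma$ maps to $-(t-1)^2$. So $e$ spans $H_1(N_0;\mathbb K)$.

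Let $N'=N_0-\mathrm{int}\,\nu e$, and consider the exact sequence
$$H_2(N_0;\mathbb K)\to H_2(N_0,N';\mathbb K)\to H_1(N';\mathbb K)\to H_1(N_0;\mathbb K)\to0 .$$
The second group is $\mathbb K$, and the first map is intersection with $e$. The boundary of $N_0$ is acyclic over $\mathbb K$, so this map is onto by Poincar\'e duality. Hence $\mu_e=0$ in $H_1(N';\mathbb K)$, and this space is spanned by $\lambda_e$. Killing $\mu_e+\lambda_e$ gives $H_1(N_1;\mathbb K)=0$.

By Taubes \cite{T1,T2}, the canonical class of $S$ has invariant $\pm1$, and every basic class of $S$ has square $2\chi(S)+3\sigma(S)$. By the adjunction inequality, every basic class vanishes on $F$. Apply (\ref{knot}) to $X_1=S_{N_1}$. The group ring of a lattice over $\mathbb F_p$ has no zero divisors, so the right side is nonzero modulo $p$.

Choose a class in $H^2(X_1;\Z)/\text{torsion}$ whose coefficient is prime to $p$, and let $\s_0$ be its pull-back to $Y_1$. This class is the sum of a basic class of $S$ and a multiple of $[F]$. So it vanishes on $F$, and $\s_0$ satisfies (\ref{dimzero}). The torsion subgroup of $H^2(X_1;\Z)$ is the kernel of the pull-back to $Y_1$, so the coefficient is $n_0(\s_0)$. Theorem \ref{cong}(1) completes the proof.
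\end{proof}

Next we describe the preimages of $T$. The fundamental group of $\bar S^1\times\partial\nu\delta$ maps onto $G\times\Gamma$, so its preimage in any cover of $W_1$ is a single 3-torus. Since $s\mapsto g\gamma$ and $\mu\mapsto1$, the image of $\pi_1(T)$ is $H_1$. Therefore $T$ has $p$ parallel lifts to $Y_1$. Each of them is preserved by $H_1$, and every other $H_k$ permutes them freely. Let $\tau\in H^2(Y_1;\Z)$ be their common dual class. It is $\Gamma$-invariant.

The preimage of $T$ in $X_1$ is homologous to $S^1\times\mu\pm p\,\partial\nu\delta$. The second term bounds, and $\mu$ is rationally a nonzero multiple of $v$ in $N_1$. So $\tau$ is a nonzero rational multiple of the pull-back of $[F]$. In particular
\begin{equation}\label{orth}
\tau\ne0,\qquad\tau^2=0,\qquad\tau\cdot c_1(\s_0)=0 .
\end{equation}

We identify $H^2(Y_2;\Z)$ with $H^2(Y_1;\Z)$ by the map of Lemma \ref{maps}. Let $\s$ be the Spin$^c$ structure on $Y_2$ with
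$$c_1(\s)=c_1(\s_0)+2(p-1)m\,\tau .$$
It is $\Gamma$-invariant, and it satisfies (\ref{dimzero}) by (\ref{orth}).

\begin{thm}\label{count}
For all sufficiently large $m$,
$$n_1(\s)=\pm p\,n_1(\s_0),$$
and for $k\neq1$ we have $SW(Y_2/H_k,\ft)=0$ for every $\ft$ which pulls back to $\s$.
\end{thm}

\begin{proof}
The basic classes of the $p$ manifolds $Y_1/H_k$ pull back to a finite subset of $H^2(Y_1;\Z)$, which does not depend on $m$. Take $m$ so large that
\begin{equation}\label{gap}
c_1(\s_0)+2jm\,\tau\ \text{ is not in this subset, for every integer }j\ne0 .
\end{equation}

Suppose that $k\neq1$. The preimage of $T$ in $Y_1/H_k$ is one torus $T_k$, whose dual class pulls back to $p\tau$. The corresponding cover of $S^1\times E_m$ unwinds only the circle factor. So $Y_2/H_k$ is obtained by a single knot surgery with $K_m$, and (\ref{knot}) gives
\begin{equation}\label{one}
\SW_{Y_2/H_k}=\pm\,\SW_{Y_1/H_k}\cdot\Delta_m\big(e^{2[T_k]}\big).
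\end{equation}
A basic class of $Y_1/H_k$ which contributes to $\ft$ must pull back to
$$c_1(\s)-2ipm\,\tau=c_1(\s_0)+2(p-1-ip)m\,\tau$$
for some $i\in\{-1,0,1\}$. Since $p-1-ip\neq0$, there is no such class by (\ref{gap}).

In $Y_1/H_1$ the preimage of $T$ consists of $p$ parallel tori. Their common dual class $[T_1]$ pulls back to $\tau$. The manifold $Y_2/H_1$ is obtained by knot surgery with $K_m$ on each of them, so
\begin{equation}\label{all}
\SW_{Y_2/H_1}=\pm\,\SW_{Y_1/H_1}\cdot\Delta_m\big(e^{2[T_1]}\big)^p .
\end{equation}
All exponents in $\Delta_m(t)^p$ are multiples of $m$. By (\ref{gap}), only the term $t^{(p-1)m}$ contributes to $n_1(\s)$. Its coefficient is $-p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Take $X=X_2$ with $m$ large. Then $\pi_1(X)=\Gamma$ and $b_2(X)=b_2(S)$. By Theorem \ref{homeo}, all these manifolds are equivariantly homeomorphic, and $g$ is topologically isotopic to the identity.

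The case $k=0$ of Theorem \ref{count} gives the vanishing hypothesis of Theorem \ref{cong}(2). By Theorem \ref{count} and Lemma \ref{nonzero},
$$\sum_{k=1}^{p-1}k^{-1}\,\frac{n_k(\s)}{p}=\pm\, n_1(\s_0)\neq0\quad\text{in }\Z_p .$$
So $g$ is not smoothly isotopic to the identity.

Since $n_0(\s_0)\neq0$, formulas (\ref{one}) and (\ref{gap}) show that $X$ has two basic classes whose pull-backs to the universal cover differ by $2pm\tau$. The divisibility of this difference tends to infinity with $m$, while any one manifold has finitely many basic classes. So infinitely many diffeomorphism types occur.
\end{proof}

\begin{rmk}
Formula (\ref{one}) is the counterpart for knot surgery of Sung's computation for connected sums: when a group permutes $p$ copies freely, its invariant solutions see one copy. Modulo $p$ this cannot be told apart from (\ref{all}), since $\Delta(t)^p\equiv\Delta(t^p)$. What detects $g$ is the quotient $(\Delta(t)^p-\Delta(t^p))/p$.
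\end{rmk}

\section{Examples of $(S,F)$ of Theorem \ref{general}}

We start from a rational elliptic surface whose base is rotated by $G$. Such actions were used by Chen \cite{chen} to produce periodic maps of large order. The invariant torus is made by braiding $p$ fibers, in the way Fintushel and Stern \cite{FS2} braid parallel symplectic tori.

Let $T^2=(\R/2\pi\Z)^2$, and define maps of $\C P^1\times T^2$ by
$$\iota(z,a,b)=(-z,-a,-b),\qquad g(z,a,b)=(\zeta z,a,b).$$
The involution $\iota$ has eight fixed points. Let $R$ be the minimal resolution of the quotient by $\iota$. It has $\chi(R)=12$ and $\sigma(R)=-8$, and $g$ acts on it holomorphically. Over each of $z=0$ and $z=\infty$ there is a tree of five spheres, made of a central sphere $T^2/\pm1$ and four exceptional curves. Let $R_\infty\subset R$ be the part where $|z|\ge4$.

\begin{lem}\label{rational}
The fixed set of $g$ in $R$ consists of the two central spheres and eight isolated points. Its complements in $R$ and in $R_\infty$ are simply connected.
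\end{lem}

\begin{proof}
Since $p$ is odd, there is no fixed point with $z\ne0,\infty$. Near a fixed point of $\iota$, the map $g$ has the form $(z,w)\mapsto(\zeta^{\pm1}z,w)$. So it rotates the exceptional curve and fixes two points on it. One lies on the central sphere. The other has weights $\zeta^{\pm2}$ and $\zeta^{\mp1}$, so it is isolated.

The parts $|z|\ge r$ and $|z|\le r$ of $R$ retract onto trees of spheres. So $R_\infty$ and $R$ are simply connected. A central sphere meets an exceptional curve once and transversely, so its meridian is null-homotopic in its complement. Removing points does not change fundamental groups.
\end{proof}

Put $z(b)=(2+\sin b)\,e^{ib/p}$ for $b\in\R/2\pi p\Z$. For small $\xi\in\C$ consider the embedded torus
$$F_\xi=\big\{\big((1+\xi)z(b),a,b\big)\ :\ a\in\R/2\pi\Z,\ b\in\R/2\pi p\Z\big\}$$
in $\C P^1\times T^2$.

\begin{lem}\label{braid}
For small $\varepsilon>0$, the tori $F_\xi$ with $|\xi|\le3\varepsilon$ embed disjointly in $R-\Fix$, and $g$ acts on each by $b\mapsto b+2\pi$. They are symplectic for a suitable symplectic form on $R$.
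\end{lem}

\begin{proof}
For the embedding it suffices to show that $F_0\cap\iota F_0=\emptyset$. A common point would give $z(b')=-z(b)$ with $b'=-b+2\pi k$. Comparing absolute values gives $\sin b=0$, so $b\in\pi\Z$. Comparing arguments then shows that the even integer $2k-2b/\pi$ is an odd multiple of $p$, which is impossible. The action of $g$ is as stated because $z(b+2\pi)=\zeta z(b)$.

The product symplectic form on $\C P^1\times T^2$ is $\iota$-invariant. It gives a symplectic form on $R$ after a modification in small neighborhoods of the singular points. Since $z$ depends only on $b$ along $F_\xi$, this form restricts to $da\wedge db$.
\end{proof}

Let $R'$ be $R$ with the tube $|\xi|<\varepsilon$ removed. Its boundary has coordinates $(b,a,\theta)$, where $\theta=\arg\xi$. Glue two copies $R_1'$ and $R_2'$ of $R'$ by the map
$$(b,a,\theta)\longmapsto(b,a,a-\theta),$$
and call the result $S$. The gluing map commutes with $g$, so $G$ acts on $S$. Let $F=F_{2\varepsilon}\subset R_1'$, with the tubular neighborhood $|\xi-2\varepsilon|\le\varepsilon/2$.

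\begin{thm}
The pair $(S,F)$ satisfies the hypotheses of Theorem \ref{general}, and $b_2(S)=22$.
\end{thm}

\begin{proof}
The manifold $S$ is a symplectic sum of two copies of $R$ along $F_0$, so it is symplectic by Gompf \cite{gompf}. The torus $F$ lies outside the region of the sum, so it is symplectic and its rational homology class is nonzero. In the coordinates $(b,a,\xi)$ its neighborhood has the form required in (2), and $v$ is a circle in the $a$-direction.

Each tube above is the product of the $a$-circle with a solid torus in the $(z,b)$-space $\C^*\times S^1$. The complement of these solid tori and their images under $\iota$ is connected. So an $a$-circle on the boundary of a tube can be moved into $R_\infty$, avoiding the interiors of the tubes and the fixed set. By Lemma \ref{rational} it is null-homotopic there. This proves (3).

For the same reason the $a$-circles of $\partial R_1'$ and $\partial R_2'$ are null-homotopic in $S-\Fix$. Under the gluing they differ by the $\theta$-circle, so the $\theta$-circle is null-homotopic as well. Killing the $\theta$-circle in $\pi_1(R_i'-\Fix)$ gives $\pi_1(R-\Fix)=1$. Hence $S-\Fix$ and $S$ are simply connected.

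We have $\chi(S)=24$ and $\sigma(S)=-16$, so $b_2(S)=22$ and $b_2^+(S)=3$. The fixed set consists of four spheres and sixteen points, and so it has Euler characteristic 24. By the Lefschetz formula, $g$ has trace 22 on $H^2(S;\Z)$. Since $g$ has finite order, it acts trivially. This proves (1).
\end{proof}

Applying Theorem \ref{general} to this pair proves Theorem \ref{main}.

\end{document}
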